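\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{gtc}{Generalized Tits Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}

\newcommand{\RA}{\operatorname{RA}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the Generalized Tits Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jankiewicz and Schreve conjectured that large powers of the centers of the irreducible spherical special subgroups of an Artin group satisfy only the evident commutation relations. They proved this for locally reducible Artin groups and for spherical Artin groups not of type $E_n$. We give one argument that applies to every Artin group. The group acts on complexes of projective modules over a zigzag algebra, and we show that each nontrivial word in the given elements increases the size of one fixed complex. We also recover the explicit exponents known in the locally reducible case.
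\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and write $m_{st}$ for the order of $st$. Its \emph{Artin group} $A$ is generated by elements $\sigma_s$, $s\in S$, subject to
\[
\underbrace{\sigma_s\sigma_t\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\cdots}_{m_{st}}\qquad(m_{st}<\infty).
\]
Tits conjectured that the only relations among the $\sigma_s^2$ are the commutations coming from pairs with $m_{st}=2$. Charney \cite{Ch} proved this for locally reducible Artin groups, and Crisp and Paris \cite{CP} proved it in general.

There is a larger family of elements for which one can ask the same question. For $T\subseteq S$, let $W_T$ and $A_T$ be the subgroups generated by $T$. Call $T$ \emph{spherical} if $W_T$ is finite, and let $\cS$ be the collection of nonempty irreducible spherical subsets. For $T\in\cS$, the square $\delta_T=\Delta_T^2$ of the fundamental element is central in $A_T$. We say that $T,U\in\cS$ are \emph{compatible} if one contains the other, or if $m_{tu}=2$ for all $t\in T$ and $u\in U$. Otherwise they \emph{cross}. Compatible sets give commuting elements, so the right-angled Artin group
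\[
\RA=\langle z_T,\ T\in\cS \mid [z_T,z_U]=1 \text{ for compatible } T,U\rangle
\]
has a homomorphism $\Phi_N\colon\RA\to A$ with $\Phi_N(z_T)=\delta_T^N$ for each $N\ge1$. Jankiewicz and Schreve \cite{JS}, amending a conjecture of Davis, Le and Schreve \cite{DLS}, proposed the following.

\begin{gtc}
For every Artin group, some $\Phi_N$ is injective.
\end{gtc}

They verified it for spherical Artin groups not of type $E_n$, with $N$ large and even \cite[Thm 1.2]{JS}. They also verified it for \emph{locally reducible} Artin groups, those in which every member of $\cS$ has at most two elements \cite[Thm 1.1]{JS}. They showed that $N=1$ fails for the braid group on four strands.

\subsection{Results}

\begin{Theorem}\label{t:main}
For every Artin group there is an $N_0$ such that $\Phi_N$ is injective for all $N\ge N_0$.
\end{Theorem}

This contains the spherical theorem of \cite{JS}, with no restriction on the type or on the parity of $N$, and it proves the conjecture for locally reducible groups. As far as we know, the general statement is new, as are the cases $E_6,E_7,E_8$. Its proof does not give the small exponents that \cite{JS} obtain for locally reducible groups, so we derive those separately.

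\begin{Theorem}[Jankiewicz--Schreve]\label{t:lr}
If $A$ is locally reducible, then $\Phi_N$ is injective for $N\ge2$. If no $m_{st}$ equals $3$, then $\Phi_N$ is injective for $N\ge1$.
\end{Theorem}

\subsection{Outlines of the proofs}

In \cite{JS}, spherical Artin groups are mapped to mapping class groups, where powers of the $\delta_T$ become multitwists. Koberda's theorem on powers of Dehn twists \cite{Ko} is then combined with a criterion for subgroups of right-angled Artin groups, which is checked on the curve systems of types $A_n$, $D_n$, $F_4$ and $H_4$ in turn. In types $E_7$ and $E_8$ these representations kill nontrivial elements of $\RA$.

We replace curves by complexes $X$ of projective modules. Such a complex has a size $\|X\|$, and the growth rate $c_T(X)$ of $\|\delta_T^nX\|$ behaves like an intersection number. We write an element of $\RA$ as a product of blocks of commuting generators, and show that each block in turn multiplies the size by a definite factor. The estimates use only ranks of linear maps and the connectedness of $T$. Neither Koberda's theorem nor the classification of finite Coxeter groups is needed.

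The action we use is due to Khovanov--Seidel \cite{KS}, Rouquier--Zimmermann \cite{RZ} and Huerfano--Khovanov \cite{HK}. A version of it, with the same auxiliary vertex and the same use of multiplicities, appears in the recent work \cite{OA} on the $K(\pi,1)$-conjecture; we use no result from that paper. Proposition~\ref{p:twist} is modelled on the classical inequality for intersection numbers under Dehn twists, which Ishida \cite{Is} used to produce free groups. The closest precedent is Keating's version of that inequality for a single spherical twist \cite{Ke}; see also \cite{BK,Vo}. The reduction to small type is the folding trick of \cite{Cr,CP}, also used in \cite{JS}.

For Theorem~\ref{t:lr} we keep the CAT(0) method of \cite{Ch,JS}, and replace their rank two computations by one short lemma about a punctured sphere.

\subsection{Organization of the paper}

Section~\ref{s:back} contains background, and Section~\ref{s:est} the estimates for a single $\delta_T$. Theorem~\ref{t:main} is proved for small type in Section~\ref{s:small} and in general in Section~\ref{s:fold}. Section~\ref{s:lr}, which is independent of Sections~\ref{s:est}--\ref{s:fold}, proves Theorem~\ref{t:lr}.

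\section{Coxeter groups and Artin groups}\label{s:back}

\subsection{Diagrams and central elements}

The \emph{Coxeter diagram} $\Gamma$ has vertex set $S$, with an edge labeled $m_{st}$ between $s$ and $t$ when $m_{st}\ge3$. It has \emph{small type} if all labels are $3$. A subset $T$ is irreducible exactly when it spans a connected subgraph. Let $\partial T$ be the set of vertices outside $T$ that have a neighbor in $T$.

\begin{lemma}\label{l:cross}
Let $T,U\in\cS$.
\begin{enumerate}
\item If $U$ is compatible with $T$ and meets $\partial T$, then $U\supsetneq T$.
\item If $U$ crosses $T$, then $U$ meets $\partial T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the definition. For the second, $T\cup U$ is connected and strictly contains $T$.
\end{proof}

We use three classical facts, the first two from \cite[Lem 5.8 and \S7]{BS} and the third from \cite[Ch.~V, \S4.8 and \S6.2]{Bo}.
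\begin{itemize}
\item[(C1)] For $T\in\cS$, the central element $\delta_T$ of $A_T$ equals $(\prod_{t\in T}\sigma_t)^h$, where the product is in any order and $h$ is the Coxeter number of $W_T$.
\item[(C2)] Suppose $\Gamma$ is a path of small type on $m-1$ vertices. Let $a$ and $b$ be the products of the generators in its two color classes. Then $aba\cdots=bab\cdots$, with $m$ factors on each side.
\item[(C3)] For $T$ connected, let $K_T$ be the matrix with zero diagonal and off-diagonal entries $2\cos(\pi/m_{st})$. Then $T$ is spherical if and only if the largest eigenvalue of $K_T$ is less than $2$. In that case this eigenvalue is $2\cos(\pi/h)$.
\end{itemize}

\subsection{Blocks and chains}

The following is a form of the Cartier--Foata normal form \cite{CF}.

\begin{definition}
A \emph{block} $M$ is a nonempty set of pairwise compatible members $T$ of $\cS$, each with a nonzero integer exponent $n_T$. It represents $\prod z_T^{n_T}$. A \emph{chain} is a sequence of blocks $M_1,\dots,M_k$, with $k\ge1$, such that for $i<k$ every member of $M_i$ crosses some member of $M_{i+1}$. It represents $M_k\cdots M_1$.
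\end{definition}

\begin{lemma}\label{l:chain}
Every nontrivial element of $\RA$ is represented by a chain.
\end{lemma}

\begin{proof}
Write the element as a product $M_k\cdots M_1$ of blocks, and allow blocks to become empty. If a member $T$ of $M_i$ is compatible with every member of $M_{i+1}$, move its power of $z_T$ into $M_{i+1}$. If $T$ is already there, add the exponents, and delete $T$ if the sum is zero. This keeps the product and lowers $\sum_i(k-i)|M_i|$, so the process stops. The empty blocks then form an initial segment, and discarding them leaves a chain.
\end{proof}

\subsection{An action of small type Artin groups}\label{ss:action}

Until the end of Section~\ref{s:small}, $\Gamma$ has small type. Add a vertex $o$ joined to every vertex of $S$, and compute $\partial T$ in the enlarged graph, so that $o\in\partial T$ for all $T\in\cS$.

The \emph{zigzag algebra} $Z$ of the enlarged graph has a $\cc$-basis consisting of elements $e_v$ and $\ell_v$ for each vertex $v$, and $a_{vr}$ for each ordered pair of adjacent vertices. The $e_v$ are orthogonal idempotents with sum $1$, and
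\[
\ell_v\in e_vZe_v,\qquad a_{vr}\in e_vZe_r,\qquad a_{vr}a_{rv}=\ell_v .
\]
All other products of two of the $a$'s and $\ell$'s vanish. Put $P_v=Ze_v$. Let $\cK$ be the homotopy category of bounded complexes of finitely generated projective left $Z$-modules.

\begin{Theorem}[{\cite[\S4.6]{HK}; see also \cite{KS,RZ}}]
The functors
\[
\sigma_vX=\Cone(P_v\otimes_\cc e_vX\longrightarrow X),
\]
where the map is multiplication, are exact autoequivalences of $\cK$. They satisfy the Artin relations up to isomorphism.
\end{Theorem}

So $A$ acts on the isomorphism classes of objects. (The relations come from homotopy equivalences of bimodule complexes, so the grading used in \cite{HK} can be forgotten.)

Let $L_v$ be the one-dimensional right module at $v$, and consider the cohomological functors
\[
H_v(X)=H^*(L_v\otimes_ZX),\qquad E_v(X)=H^*(e_vX)=\bigoplus_i\Hom_\cK(P_v,X[i]).
\]
Denote their total dimensions by $\mu_v(X)$ and $\eta_v(X)$, and set $\|X\|=\sum_v\mu_v(X)$. These three functions are subadditive on exact triangles. For a morphism $f$, we write $\mu_v(f)$ and $\eta_v(f)$ for the ranks of $H_v(f)$ and $E_v(f)$.

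Every object is isomorphic to a \emph{minimal} complex, whose differential has entries in the radical of $Z$. For such a complex, $\mu_v(X)$ counts the summands $P_v$ in its terms. Thus $X$ is an iterated extension of shifted modules $P_v$, with $\mu_v(X)$ copies of each. In particular
\begin{equation}\label{e:lip}
\eta_v(X)\le2\|X\|,\qquad \|gX\|\le\|X\|\max_v\|gP_v\|\quad(g\in A).
\end{equation}
We say $X$ is \emph{supported in $T$} if $\mu_r(X)=0$ for all $r\notin T$.

The cone of the canonical map $X\to\sigma_vX$ is a sum of $\eta_v(X)$ shifted copies of $P_v$. Hence this map is an isomorphism on $H_r$ for $r\ne v$, and
\begin{equation}\label{e:out}
\mu_r(gX)=\mu_r(X)\qquad(g\in A_T,\ r\notin T).
\end{equation}
The canonical map is zero on $E_v$, because $e_vP_v\otimes e_vX\to e_vX$ is split surjective.

\section{Powers of one central element}\label{s:est}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $\Gamma$. Throughout this section $T\in\cS$ and $\delta=\delta_T$.

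\subsection{Two lemmas}

\begin{lemma}\label{l:rank}
If $v,r$ are adjacent and $f,g,h$ are composable morphisms, then
\[
\mu_r(hgf)\le\mu_v(f)+\eta_v(g)+\mu_v(h).
\]
In particular, $\mu_r(X)\le2\mu_v(X)+\eta_v(X)$ for every object $X$.
\end{lemma}

\begin{proof}
If $F'\to F\to F''$ is an exact sequence of functors to finite-dimensional vector spaces, then
\begin{equation}\label{e:chase}
\rk F(gf)\le\rk F''(f)+\rk F'(g).
\end{equation}
Indeed, on a subspace of codimension at most $\rk F''(f)$, the map $F(f)$ takes values in the image of $F'$.

Let $J\subset e_vZ$ be the right module spanned by $\ell_v$ and the $a_{vu}$. Then $\cc\ell_v\cong L_v\cong e_vZ/J$ and $J/\cc\ell_v\cong\bigoplus_uL_u$, where $u$ runs over the neighbors of $v$. With $R(X)=H^*(J\otimes_ZX)$, the long exact sequences give exact sequences of functors
\[
R\to\textstyle\bigoplus_uH_u\to H_v,\qquad H_v\to R\to E_v .
\]
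By \eqref{e:chase}, the first gives $\mu_r(hgf)\le\mu_v(f)+\rk R(hg)$ and the second gives $\rk R(hg)\le\eta_v(g)+\mu_v(h)$. For the last statement take identity maps.
\end{proof}

\begin{lemma}\label{l:shift}
For $t\in T$, the object $\delta P_t$ is a shift of $P_t$. Consequently $\delta$ preserves $\eta_t$, on objects and on morphisms. If $G$ is supported in $T$, then $\mu_v(\delta G)=\mu_v(G)$ for all $v$.
\end{lemma}

\begin{proof}
Let $X$ be a minimal complex isomorphic to $\delta P_t$. Since $\sigma_tP_t\cong P_t[1]$ and $\sigma_t$ commutes with $\delta$, we have $\sigma_tX\cong X[1]$. For $r\ne t$, the finite-dimensional graded space $H_r(X)\cong H_r(\sigma_tX)$ is then isomorphic to its own shift, so it vanishes. Thus all terms of $X$ are sums of copies of $P_t$.

Let $a\le b$ be the extreme degrees of $X$. A map $X^a\to X^b$ that identifies a summand of one with a summand of the other defines a chain map $X\to X[b-a]$, which is nonzero on $H_t$. But $\Hom(X,X[i])\cong\Hom(P_t,P_t[i])=0$ for $i\ne0$. So $a=b$, and since $X$ is indecomposable it is a shift of $P_t$.

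The claim about $\eta_t$ follows. If $G$ is supported in $T$, then $\delta^{\pm1}G$ is an iterated extension of shifted $P_t$'s with the same multiplicities as $G$. Hence $\mu_v(\delta^{\pm1}G)\le\mu_v(G)$, and applying this also to $\delta G$ gives equality.
\end{proof}

\subsection{Intersection numbers}

Fix an object $X$. Composing the canonical maps along the positive word in (C1) gives a morphism $\varphi\colon X\to\delta X$. Put $Y_n=\delta^nX$ and $\varphi_n=\delta^n(\varphi)$, so that we have a sequence
\[
\cdots\longrightarrow Y_{-1}\xrightarrow{\varphi_{-1}}Y_0\xrightarrow{\varphi_0}Y_1\longrightarrow\cdots .
\]
(Passing to a skeleton of $\cK$, we may assume that $\delta$ is strictly invertible.)

Every $v\in T$ occurs in the word, so $\eta_v(\varphi)=0$, and then $\eta_v(\varphi_n)=0$ by Lemma~\ref{l:shift}. The cone of $\varphi$ is supported in $T$, and by \eqref{e:out} so is the cone of each $\varphi_n$. Therefore the $\varphi_n$ are isomorphisms on $H_r$ for $r\notin T$, and for $n\ge0$ the cone $G_n$ of $Y_0\to Y_n$ is supported in $T$.

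\begin{Prop}\label{p:twist}
There is a number $c_T(X)\ge0$ such that, for all $n\in\zz$ and all $v$,
\[
\bigl|\,\|\delta^nX\|-|n|\,c_T(X)\bigr|\le\|X\|,\qquad
\mu_v(\delta^nX)\le\mu_v(X)+|n|\,c_T(X).
\]
In particular $c_T(X)=\lim_{n\to\infty}\|\delta^nX\|/n$, and $c_T(X)\lesssim\|X\|$.
\end{Prop}

\begin{proof}
Fix $v$. Let $p(n)=\mu_v(Y_n)$ and $q(n)=\mu_v(G_n)$, and for $a\le b$ let $\rho(a,b)$ be the rank of $H_v(Y_a)\to H_v(Y_b)$. The cone of $Y_a\to Y_b$ is $\delta^aG_{b-a}$. By the long exact sequence and Lemma~\ref{l:shift},
\[
p(a)+p(b)-2\rho(a,b)=q(b-a).
\]
The rank of a composite is at most the rank of either factor, so for $k\ge1$
\[
\rho(a,a+k)\le\rho(a+1,a+k),\qquad\rho(a+1-k,a+1)\le\rho(a+1-k,a).
\]
Substituting the formula for $\rho$ turns these two inequalities into
\[
|p(a+1)-p(a)|\le q(k)-q(k-1).
\]
Let $c_v=\sup_a|p(a+1)-p(a)|$. Summing over $1\le k\le|n|$ gives
\[
|n|c_v\le q(|n|)\le p(0)+p(n).
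\]
Clearly also $p(n)\le p(0)+|n|c_v$. So $c_T(X)=\sum_vc_v$ satisfies both inequalities. The last bound follows from the case $n=1$ and \eqref{e:lip}.
\end{proof}

\begin{lemma}\label{l:inv}
If $U$ is compatible with $T$, then $c_T(\delta_UX)=c_T(X)$.
\end{lemma}

\begin{proof}
Suppose first that $U\supseteq T$. Then $G_n$ is supported in $U$, so $\|\delta_UG_n\|=\|G_n\|$ by Lemma~\ref{l:shift}. The triangle $X\to\delta^nX\to G_n$ and its image under $\delta_U$ show that $\|\delta^n\delta_UX\|-\|\delta^nX\|$ is bounded as $n\to\infty$.

Otherwise, let $u\in U$. Either $u\in T$, or $u\notin T\cup\partial T$ and $\delta P_u\cong P_u$. In both cases $\sigma_u$ commutes with $\delta$, and $\eta_u(\delta^nX)=\eta_u(X)$. Hence $\|\delta^n\sigma_uX\|=\|\sigma_u\delta^nX\|$ differs from $\|\delta^nX\|$ by at most $\eta_u(X)$. So $c_T(\sigma_uX)=c_T(X)$ for every $X$ and every $u\in U$.
\end{proof}

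The next lemma lets a bound at one vertex spread through $T$ and out to $\partial T$.

\begin{lemma}\label{l:spread}
Let $s\in T$.
\begin{enumerate}
\item $\|\delta^nX\|\lesssim\|X\|+\mu_s(\delta^nX)$, uniformly in $n\in\zz$.
\item $\mu_t(X)\lesssim\mu_s(X)+c_T(X)$ for every $t\in\partial T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $v\notin T$ we have $\mu_v(\delta^nX)=\mu_v(X)$. For $v\in T$ we have $\eta_v(\delta^nX)=\eta_v(X)\le2\|X\|$. Now apply the last statement of Lemma~\ref{l:rank} along paths in $T$ starting at $s$.

(2) Choose a path $s=v_0,v_1,\dots,v_d=t$ with $v_0,\dots,v_{d-1}\in T$ and $d\le|S|$. We claim that for all $a$ and all $i\le d$,
\[
\mu_{v_i}(Y_a\to Y_{a+2^i-1})\le\sum_{j=0}^{2^i-1}\mu_s(Y_{a+j}).
\]
For $i=0$ the map is the identity. To pass from $i$ to $i+1$, apply Lemma~\ref{l:rank} to
\[
Y_a\longrightarrow Y_{a+2^i-1}\longrightarrow Y_{a+2^i}\longrightarrow Y_{a+2^{i+1}-1},
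\]
recalling that $\eta_{v_i}$ vanishes on the middle map. This proves the claim.

Take $a=0$ and $i=d$. Since $t\notin T$, the left side is $\mu_t(X)$. By Proposition~\ref{p:twist}, the right side is at most $2^d\mu_s(X)+4^dc_T(X)$.
\end{proof}

\section{Generalized Tits Conjecture for small type Artin groups}\label{s:small}

A block $M$ acts on objects through $\Phi_1(M)=\prod\delta_U^{n_U}$.

\begin{lemma}\label{l:block}
Let $M$ be a block, $X$ an object, and $Y=MX$.
\begin{enumerate}
\item $|n_U|\,c_U(X)\lesssim\|X\|+\|Y\|$ for each member $U$ of $M$.
\item If every member of $M$ crosses a member of the block $M'$, then
\[
\|Y\|\lesssim\|X\|+\max_{V\in M'}c_V(Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
List the members of $M$ as $U_1,\dots,U_l$ in order of nonincreasing size, with exponents $n_1,\dots,n_l$. Put $X_0=X$ and $X_j=\delta_{U_j}^{n_j}X_{j-1}$, so that $X_l=Y$. Since $l\le|\cS|$, an induction on $j$ costs only a constant. We first show that
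\begin{equation}\label{e:peel}
\|X_j\|\lesssim\|X_{j-1}\|+\mu_t(Y)\qquad\text{for every }t\in U_j .
\end{equation}
If $t$ lies in no later set $U_i$, $i>j$, then $\mu_t(Y)=\mu_t(X_j)$ by \eqref{e:out}, and \eqref{e:peel} is Lemma~\ref{l:spread}(1).

Otherwise let $U_i$ be the first later set containing $t$. Then $U_i\subsetneq U_j$, and as $U_j$ is connected there is an $r\in U_j\cap\partial U_i$. A later set containing $r$ would strictly contain $U_i$ by Lemma~\ref{l:cross}(1), contrary to the choice of $i$. So \eqref{e:peel} holds with $r$ in place of $t$. Moreover, Lemma~\ref{l:spread}(2), Lemma~\ref{l:inv} and Proposition~\ref{p:twist} give
\[
\mu_r(Y)\lesssim\mu_t(Y)+c_{U_i}(Y)=\mu_t(Y)+c_{U_i}(X_{j-1})\lesssim\mu_t(Y)+\|X_{j-1}\|.
\]
This proves \eqref{e:peel}.

(1) By \eqref{e:peel} and induction, $\|X_j\|\lesssim\|X\|+\|Y\|$ for all $j$. By Lemma~\ref{l:inv} and Proposition~\ref{p:twist},
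\[
|n_j|\,c_{U_j}(X)=|n_j|\,c_{U_j}(X_{j-1})\le\|X_{j-1}\|+\|X_j\|.
\]

(2) Let $V\in M'$ cross $U_j$. By Lemma~\ref{l:cross}(2), we can choose $s\in V\cap\partial U_j$ and $t\in U_j\cap\partial V$. By Lemma~\ref{l:cross}(1), none of $U_j,\dots,U_l$ contains $s$, so $\mu_s(Y)=\mu_s(X_{j-1})\le\|X_{j-1}\|$. Lemma~\ref{l:spread}(2), applied to $V$, gives $\mu_t(Y)\lesssim\|X_{j-1}\|+c_V(Y)$. Then \eqref{e:peel} gives
\[
\|X_j\|\lesssim\|X_{j-1}\|+c_V(Y),
\]
and we conclude by induction on $j$.
\end{proof}

\begin{Prop}\label{p:small}
If $\Gamma$ has small type, there is an $N_0$ with the following property. For every chain $M_1,\dots,M_k$ whose exponents all have absolute value at least $N_0$, we have $\Phi_1(M_k\cdots M_1)\ne1$.
\end{Prop}

\begin{proof}
Let $N$ be the least absolute value of an exponent. Put $a_i=\|M_i\cdots M_1P_o\|$, so that $a_0=1$. Lemma~\ref{l:spread}(2) with $t=o$ shows that $1\lesssim c_T(P_o)$ for all $T\in\cS$. Apply Lemma~\ref{l:block}(1) to $M_1$. For $1\le i<k$, apply Lemma~\ref{l:block}(2) to $M_i$ and Lemma~\ref{l:block}(1) to $M_{i+1}$. We obtain a constant $C\ge1$, depending only on $\Gamma$, with
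\[
N\le C(a_0+a_1),\qquad a_i\le Ca_{i-1}+\frac CN(a_i+a_{i+1})\quad(1\le i<k).
\]
Suppose $N\ge N_0:=2C(2C+1)$. The first inequality gives $a_1\ge2Ca_0$. If $a_i\ge2Ca_{i-1}$ and $i<k$, the second gives
\[
a_{i+1}\ge\Bigl(\frac N{2C}-1\Bigr)a_i\ge2Ca_i .
\]
Hence $a_k>1$, so $M_k\cdots M_1$ does not fix $P_o$.
\end{proof}

\section{Generalized Tits Conjecture for other Artin groups}\label{s:fold}

Now let $\Gamma$ be arbitrary. We use a folding homomorphism as in \cite{Cr,CP}, in the product form that comes from Temperley--Lieb fusion rules \cite{EH,HL}.

For an edge $e$ of $\Gamma$, let $m_e$ be its label, except that $m_e=3$ if the label is $\infty$. Put $I=\prod_e\{1,\dots,m_e-1\}$. Let $\widetilde\Gamma$ be the small type diagram on $S\times I$ in which $(s,i)$ and $(t,j)$ are adjacent when $e=\{s,t\}$ is an edge, $|i_e-j_e|=1$, and all other coordinates of $i$ and $j$ agree. Let $\widetilde A$ be its Artin group. A \emph{lift} of $T\in\cS$ is a connected component of $T\times I$. A vertex over $s$ has a neighbor over each neighbor of $s$, so every lift of $T$ projects onto $T$.

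\begin{lemma}\label{l:fold}
There is a homomorphism $\Psi\colon A\to\widetilde A$ with $\Psi(\sigma_s)=\prod_{i\in I}\sigma_{(s,i)}$. The lifts $\widetilde T$ of $T\in\cS$ are spherical, and $\Psi(\delta_T)=\prod_{\widetilde T}\delta_{\widetilde T}$.
\end{lemma}

\begin{proof}
There are no edges over a single vertex or over a pair with $m_{st}=2$. Over an edge $e$ lies a disjoint union of paths on $m_e-1$ vertices, each of which alternates between the two ends of $e$. So $\Psi$ is well defined by (C2).

Let $h$ be the Coxeter number of $T$. By (C3) and the Perron--Frobenius theorem, $K_T$ has a positive eigenvector $(p_s)$ with eigenvalue $2\cos(\pi/h)$. The identity $\sin(x+\theta)+\sin(x-\theta)=2\cos\theta\sin x$ shows that
\[
(s,i)\longmapsto p_s\prod_e\sin(i_e\pi/m_e)
\]
is a positive eigenvector of each $K_{\widetilde T}$, with the same eigenvalue. This eigenvalue is therefore the largest one, and by (C3) each $\widetilde T$ is spherical with Coxeter number $h$. The formula for $\Psi(\delta_T)$ now follows from (C1).
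\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Represent a nontrivial $w\in\RA$ by a chain, using Lemma~\ref{l:chain}. In each block, replace every member $T$ by all of its lifts, each with exponent $Nn_T$. We check that the result is a chain for $\widetilde\Gamma$.

Lifts of compatible sets are compatible. This is clear when no edge joins them. If $T\subseteq U$, a lift of $T$ lies in one lift of $U$ and is not adjacent to the others.

Next suppose that $T$ crosses $U$, and let $\widetilde T$ be a lift of $T$. Choose $u\in U\cap\partial T$ and a vertex of $\partial\widetilde T$ over $u$. Let $\widetilde U$ be the lift of $U$ through that vertex. It does not contain $\widetilde T$, because $U$ does not contain $T$. So it crosses $\widetilde T$ by Lemma~\ref{l:cross}(1).

By Lemma~\ref{l:fold}, the image of the new chain in $\widetilde A$ is $\Psi(\Phi_N(w))$. By Proposition~\ref{p:small}, it is nontrivial once $N$ is at least the constant $N_0$ of $\widetilde\Gamma$.
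\end{proof}

\section{Exponents for locally reducible Artin groups}\label{s:lr}

\subsection{Dihedral Artin groups}

Let $S=\{s,t\}$ with $3\le m=m_{st}<\infty$, and abbreviate $\sigma_s,\sigma_t$ to $s,t$ and $\delta_S$ to $\delta$. Let $\Lambda$ be the cover of the rose on $s,t$ that corresponds to the quotient $W$. It is a necklace of $2m$ circles. Number them consecutively, so that circles $0$ and $1$ meet at the base vertex. A word in $s,t$ is an edge path in $\Lambda$, and each of its \emph{syllables} (maximal powers of one generator) stays on one circle.

The pure Artin group $PA=\ker(A\to W)$ is the fundamental group of the complement of the $m$ complexified mirrors in $\cc^2$. The graph $\Lambda$ sits in this complement as the $1$-skeleton of the Salvetti complex \cite{Sa}, with one vertex in each real chamber and one circle around each wall between adjacent chambers. Projectivizing splits the complement as the product of $\cc^*$, which carries $\delta$, and a sphere with $m$ punctures. A union $\Lambda'$ of $m-1$ consecutive circles maps to a row of circles around $m-1$ of the punctures, and this is a spine of the punctured sphere. Hence, if $\Lambda'$ contains the base vertex,
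\begin{equation}\label{e:split}
PA=\pi_1(\Lambda')\times\langle\delta\rangle .
\end{equation}

\begin{lemma}\label{l:dih}
Let $N\ge1$, with $N\ge2$ if $m=3$. Then $\Phi_N$ is injective. If a reduced word in $s,t$ with at most $m$ syllables represents an element of $\Phi_N(\RA)$, then all its exponents are divisible by $2N$.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{e:split}, with $\Lambda'$ containing circles $0$ and $1$.

Let $w$ be a word as in the statement. It traces a loop in $\Lambda$, and the circles carrying its syllables form a walk of at most $m-1$ steps that starts and ends in $\{0,1\}$. Each further circle that it visits costs at least two steps. So $w$, together with circles $0$ and $1$, lies in at most $2+\lfloor(m-1)/2\rfloor$ consecutive circles. For $m\ge4$ this number is at most $m-1$.

Suppose that $w$ and circles $0,1$ lie in a common $\Lambda'$. By \eqref{e:split}, $w$ is equal in $\pi_1(\Lambda')$ to a word in $s^{2N}$ and $t^{2N}$. As $\pi_1(\Lambda')$ is a subgroup of the free group on $s,t$, the conclusion follows.

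In the remaining case $m=3$ and, up to symmetry, $w=t^is^{2j}t^k$ with $i,k$ odd and $j\ne0$. Since $\delta=ts^2ts^2$, the image of $w$ in $PA/\langle\delta\rangle$ is $t^{i-1}(s^{-2}t^{-2})^jt^{k+1}$. This quotient is free on $s^2,t^2$, and the reduced form of the image has a syllable $s^{\pm2}$. As $N\ge2$, this contradicts $w\in\Phi_N(\RA)$.
\end{proof}

\subsection{The Deligne complex}

Let $A$ be locally reducible. Let $K$ be the realization of the poset of spherical subsets of $S$, including $\emptyset$, with the Moussong metric \cite{CD}. The \emph{Deligne complex} is $D(A)=(A\times K)/{\sim}$, where $(g,x)\sim(g',x)$ if $g^{-1}g'\in A_T$ for the least vertex $T$ of the simplex carrying $x$. We use two facts from \cite{CD,Ch}.
\begin{itemize}
\item $D(A)$ is CAT(0) \cite[Thm 3.2]{Ch}.
\item The link of the vertex $T$ is the spherical join of its link in $K_{\ge T}$ with one factor for each component of $T$. For a component $\{s\}$, the factor is the discrete set $\langle\sigma_s\rangle$. For a component $\{s,t\}$, it is the graph with an edge of length $\pi/m_{st}$ from $g\langle\sigma_s\rangle$ to $g\langle\sigma_t\rangle$ for each $g\in A_{\{s,t\}}$.
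\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:lr}]
Every connected spherical diagram with at least three vertices has a label $3$, so $A$ is locally reducible under either hypothesis. Define $D(\RA)$ like $D(A)$, with the same $K$ and the subgroups $\RA_T=\langle z_U\mid U\subseteq T\rangle$. It is connected. Its links have the same join decompositions, since $\RA_T$ is the product of the groups belonging to the components of $T$. The homomorphism $\Phi_N$ induces $f\colon D(\RA)\to D(A)$.

We claim that on each factor of a link, $f$ preserves the truncated distance $\min(d,\pi)$. Only a component $\{s,t\}$ needs an argument. Put $m=m_{st}$ and $R=\Phi_N(\RA_{\{s,t\}})$. By Lemma~\ref{l:dih}, $\Phi_N$ is injective on $\RA_{\{s,t\}}$, and $R$ meets $\langle\sigma_s\rangle$ and $\langle\sigma_t\rangle$ in $\langle\sigma_s^{2N}\rangle$ and $\langle\sigma_t^{2N}\rangle$. So $f$ is an isomorphism onto the subgraph whose edges are the elements of $R$.

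Consider a reduced edge path $g_1,\dots,g_l$, with $l\le m-1$, from an endpoint of an edge $g_0\in R$ to an endpoint of an edge $g_{l+1}\in R$. The $l+1$ elements $g_i^{-1}g_{i+1}$ are alternately powers of $\sigma_s$ and of $\sigma_t$, and only the first and last can be trivial. Their product lies in $R$, so Lemma~\ref{l:dih} puts every $g_i$ in $R$. Thus each geodesic of length less than $\pi$ with endpoints in the subgraph stays in it. This proves the claim.

The metrics on spherical joins and Euclidean cones depend only on truncated distances \cite[Ch.~I.5]{BH}. So $f$ is an isometric embedding near each vertex. The same then holds near every point, because the local picture is constant along open simplices. Thus $f$ sends geodesics to local geodesics, and these are geodesics since $D(A)$ is CAT(0). Hence $f$ is injective. On the orbit of the vertex $\emptyset$ it is the map $\Phi_N$.
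\end{proof}

\section{Questions}

The constant $N_0$ in Theorem~\ref{t:main} depends on $\Gamma$, mainly through the paths used in Lemma~\ref{l:spread}. The following therefore remains open; for braid groups it was raised in \cite{JS}.

\begin{Question}
Is there one exponent that works for all Artin groups? Does $N=2$ work?
\end{Question}

\end{document}
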